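\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title[The honeycomb inequality on the sphere]{The honeycomb inequality on the sphere\\ and the minimality of the cubical partition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Fejes T\'oth's lower bound for the perimeter of a partition of the sphere into $N$ convex chambers of equal area holds, for every $N$, without any convexity or connectedness assumption. In particular the cubical partition, the last regular partition whose minimality was in question, is the unique minimizer for $N=6$. We also obtain sharp global stability inequalities for the cubical and the dodecahedral partitions. The proof lifts the interfaces through the Hopf fibration, and reduces the problem to an inequality about a single edge.
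\end{abstract}

\maketitle

\section{Introduction}

The honeycomb theorem \cite{HalesPlane} states that regular hexagons divide the plane into unit areas with the least perimeter. On the unit sphere $\Sp^2$, the counterparts of the hexagonal tiling are the {\it regular partitions}, made of congruent regular polygons meeting in threes. There are four of them: the partition into three lunes, and the radial projections of the tetrahedron, the cube, and the dodecahedron. To formulate the corresponding problem, let us call {\it partition} a finite family $\E=\{\E(h)\}_{h=1}^M$ of sets of finite perimeter which, up to null sets, are disjoint and cover $\Sp^2$. The chambers $\E(h)$ need not be connected. We write $|E|$ for the area of a set $E$, and
\[
P(\E)=\frac12\sum_{h=1}^MP(\E(h))
\]
for the total length of the interfaces of $\E$.

In 1943 Fejes T\'oth \cite{FT43,FT64} proved that a partition into $N\ge3$ {\it convex} chambers of equal area satisfies
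\begin{equation}\label{FT}
P(\E)\ge L_N:=6(N-2)\,\arccos\Big(\frac2{\sqrt3}\,\cos\frac{\pi N}{6(N-2)}\Big)\,.
\end{equation}
The regular partitions, for which $N=3,4,6,12$, give equality, and they have long been conjectured to be minimizers among all partitions. This was proved by Masters \cite{Masters} for $N=3$, by Hales \cite{HalesSphere} for $N=12$, and by Engelstein \cite{Engelstein} for $N=4$. The case $N=6$ is supported by numerical evidence \cite{CoxFlikkema} but, to our knowledge, has remained open. Our first theorem removes the convexity assumption from \eqref{FT} for all $N\ge5$, and so, together with \cite{Masters,Engelstein}, for all $N$.

\begin{theorem}[Honeycomb inequality on the sphere]\label{thm main}
If $N\ge5$, then every partition $\E=\{\E(h)\}_{h=1}^M$ of $\Sp^2$ satisfies
\begin{equation}\label{main}
P(\E)\ge\frac{L_N}{N-1}\,\bigg(\sum_{h=1}^M\min\Big\{1,\frac{N\,|\E(h)|}{4\pi}\Big\}-1\bigg)\,.
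\end{equation}
In particular, $P(\E)\ge L_N$ for every partition into $N$ chambers of equal area. For such a partition, equality holds if and only if $N\in\{6,12\}$ and $\E$ is regular. Thus the cubical partition, with perimeter $12\arccos(1/3)$, is the only least-perimeter partition of $\Sp^2$ into six equal areas.
\end{theorem}

\begin{remark}
For $N\ge5$ different from $6$ and $12$ the bound is not attained, and we do not identify the minimizers. On the other hand $L_N/(N-1)\sim12^{1/4}\sqrt{4\pi/N}$ as $N\to\infty$. If a bounded planar cluster with areas $a_h$ is rescaled by $\sqrt{4\pi/N}$ and placed on $\Sp^2$, then \eqref{main} shows in the limit that its perimeter is at least $12^{1/4}\sum_h\min\{1,a_h\}$. This is the planar inequality of Hales \cite{HalesPlane}, of which we therefore obtain a new and short proof.
\end{remark}

The cubical and the dodecahedral partitions are also stable in a quantitative sense. This is the property established for planar double bubbles by Cicalese, Leonardi, and Maggi \cite{CLM}, who raised the question of its validity for other isoperimetric clusters.

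\begin{theorem}[Global stability inequalities]\label{thm stability}
Let $N\in\{6,12\}$, and let $\E_0$ be a regular partition with $N$ chambers. There exists $\kappa>0$ such that every partition $\E$ of $\Sp^2$ into $N$ chambers of equal area satisfies, after a rotation and a relabeling,
\begin{equation}\label{stability}
P(\E)\ge P(\E_0)+\kappa\,\Big(\sum_{h=1}^N|\E(h)\Delta\E_0(h)|\Big)^2\,.
\end{equation}
\end{theorem}

\begin{remark}
The exponent $2$ is optimal. Displace one edge of $\E_0$ in the normal direction by $t\,u$, where $u\ne0$ is smooth, compactly supported, and odd about the midpoint. The areas are unchanged, the perimeter increases by $O(t^2)$, and the distance from the rotations of $\E_0$ is of order $|t|$.
\end{remark}

Let us place these results in context. The planar double bubble theorem \cite{Foisy} has been extended, through the work of Milman and Neeman \cite{MN} among others, to a complete solution of Sullivan's multi-bubble conjecture in $\R^n$ and $\Sp^n$; see the recent preprints of Wang \cite{Wang}, of Lu, Wang, Xia, and Zhang \cite{LWXZ}, and of Xu \cite{Xu}. These theorems concern at most $n+2$ chambers, hence at most four on $\Sp^2$, and in their minimizers any two chambers are adjacent. Very few minimizers are known beyond that range. Quadratic stability has been proved for double bubbles in the plane \cite{CLM} and in all dimensions \cite{Zhang}, and for hexagonal tilings of flat tori \cite{CarocciaMaggi}.

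The obstacle to removing convexity from \eqref{FT} is that a chamber saves perimeter by bulging into its neighbors. Hales compensates for this with a penalty, proportional to the truncated area between each edge and its chord, and proves a penalized isoperimetric inequality for curvilinear polygons through a case analysis. We borrow from him the function $\min\{1,\cdot\}$ in \eqref{main} and the deletion of edges used to control small components, and from Fejes T\'oth the combination of Euler's formula with a tangent line estimate.

What is new is that no inequality for polygons is needed. We lift each oriented edge $e$ horizontally through the Hopf fibration $\Sp^3\to\Sp^2$, and use the lift to attach to $e$ an angle $\phi(e)$. For a side of a regular $n$-gon of area $4\pi/N$, this angle is $\pi/n$. The triangle inequality in $\Sp^3$ shows that the angles of the sides of {\it any} region of area $4\pi/N$ add up to at least $\pi$. It then suffices to bound $\phi(e)+\phi(\bar e)$, where $\bar e$ is the reversed edge, by an affine function of the length of $e$. The interpretation of area as holonomy, and of isoperimetric problems as problems about horizontal curves, is classical; see \cite{Pinkall,Montgomery}. Since the argument applies to arbitrary competitors, it yields \eqref{stability} without the selection principle and the regularity theory used in \cite{CLM}.

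Section \ref{section reduction} reduces both theorems to a class of networks which we call irreducible. In section \ref{section proofs} we deduce the theorems from two results on networks, and these are proved in section \ref{section networks}. Appendix \ref{appendix} contains the elementary estimates on the constants.

\section{Reduction to irreducible networks}\label{section reduction}

\subsection{Notation and networks}
From now on $N\ge5$ is fixed. The letter $C$ and the symbol $O(\cdot)$ refer to constants depending on $N$ only. We set
\[
A=\frac{4\pi}N\,,\qquad c=1-\frac2N\ge\frac35\,,\qquad s=\sqrt{1-c^2}\le\frac45\,,
\]
so that $A=2\pi(1-c)$, and we write $\alpha(G)=|G|/A$. The isoperimetric inequality $P(G)^2\ge|G|(4\pi-|G|)$ gives
\begin{equation}\label{isop}
P(G)\ge2\pi s\,\min\{1,\sqrt{\alpha(G)}\}\qquad\mbox{if $|G|\le2\pi$}\,.
\end{equation}
We shall use the function
\[
\eta(\phi)=\arccos\frac{\cos\phi}{\cos c\phi}\,,\qquad 0\le\phi\le\frac\pi2\,,
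\]
and the constants
\[
\phi_0=\frac\pi{6c}\,,\qquad\eta_0=\eta(\phi_0)\,,\qquad\sigma=\eta'(\phi_0)\,,\qquad\mu=\sigma\phi_0-\eta_0\,,\qquad\e=\frac{6\mu}{\pi\sigma}\,.
\]
Thus $\sigma\phi-\mu$ is the tangent line to $\eta$ at $\phi_0$, and
\begin{equation}\label{LN}
L_N=6(N-2)\,\eta_0=\pi\sigma N-2\mu\,(3N-6)=\pi\sigma N\,(1-\e c)\,.
\end{equation}
The following lemma is proved in Appendix \ref{appendix}.

\begin{lemma}\label{lemma constants}
We have $\eta'>0$ and $\eta''>0$ on $(0,\pi/2)$. Moreover $\phi_0<1$, $\mu>0$, and
\[
\sigma\le1.175\,s\,,\quad\e\le0.18\,,\quad\frac{L_N}{N-1}\le\frac32\,\pi s\,,\quad\eta(1)\le\frac{\pi s}2\,,\quad\eta'(1)\ge1.04\,\sigma\,.
\]
\end{lemma}

Let $\Gamma\subset\Sp^2$ be a finite, possibly empty, union of closed circular arcs, and call {\it faces} the components of $\Sp^2\setminus\Gamma$. We say that $\Gamma$ is a {\it network} if all but finitely many of its points lie on the boundaries of two distinct faces. The {\it vertices} of $\Gamma$ are the points from which at least three branches issue, together with one point chosen on each component of $\Gamma$ that is a simple closed curve. They cut $\Gamma$ into piecewise smooth {\it edges}, which may be loops. The {\it sides} of a face are the edges on its boundary, oriented so that the face lies on their left. Each oriented edge is a side of exactly one face.

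Let $V$, $E$, $F$ denote the numbers of vertices, edges, and faces. Suppose that $\Gamma$ has $K\ge1$ components, of which $K_0$ are simple closed curves. From $V-E+F=1+K$ and $2E\ge3V-K_0$ we get $E\le3F-3-3K+K_0$. Hence, unless $\Gamma$ is empty or a simple closed curve,
\begin{equation}\label{euler}
E\le3F-6\,,\qquad\mbox{and equality implies that $\Gamma$ is connected}\,.
\end{equation}

We denote by $\de(\E)$ the left-hand side of \eqref{main} minus its right-hand side. For a network, we apply this definition to the partition into faces:
\[
\de(\Gamma)=\Ha^1(\Gamma)-\frac{L_N}{N-1}\Big(\sum_G\min\{1,\alpha(G)\}-1\Big)\,.
\]
Notice that $\de(\emptyset)=0$.

\subsection{Deletion of long edges}
A network is {\it irreducible} if every side of every face $G$ has length less than $2\pi s\min\{1,\alpha(G)\}$. By \eqref{isop}, a simple closed curve is not irreducible. Thus \eqref{euler} holds for all nonempty irreducible networks.

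\begin{theorem}\label{thm reduction}
Given a partition $\E=\{\E(h)\}_{h=1}^M$ and $\rho>0$, there exist an irreducible network $\Gamma$, a partition $\G=\{\G(h)\}_{h=1}^M$ whose chambers are unions of faces of $\Gamma$, and a number $m\ge0$, such that
\begin{gather}\label{red1}
\de(\Gamma)+\frac{\pi s}2\,m\le\de(\E)+\rho\,,
\\\label{red2}
\sum_{h=1}^M|\E(h)\Delta\G(h)|\le2A\,m+\rho\qquad\mbox{if $m<1$}\,.
\end{gather}
\end{theorem}

\begin{proof}
We use the density of polygonal partitions \cite{BCG}: a finite partition of an open square $Q\subset\R^2$ into sets of finite perimeter is the $L^1$-limit of partitions of $Q$ whose interfaces are finite unions of segments, in such a way that the integrals over the interfaces of any given function in $C^0(\overline Q)$ converge. Apply this to a stereographic image of $\E$, with the conformal factor as the function. Take $Q$ so large that the spherical length of $\partial Q$ and the spherical area of $\R^2\setminus Q$ are small, and assign $\R^2\setminus Q$ to the first chamber. We obtain a partition $\E'$, whose interfaces form a network $\Gamma'$, with
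\[
\de(\E')\le\de(\E)+\rho\,,\qquad\sum_h|\E(h)\Delta\E'(h)|\le\rho\,.
\]
Each face of $\Gamma'$ carries the label of the chamber that contains it. Since $\min\{1,\cdot\}$ is subadditive, $\de(\Gamma')\le\de(\E')$.

If $\Gamma'$ is not irreducible, then there are two faces $G_1$, $G_2$ with $|G_1|\le|G_2|$ that share an edge of length at least $2\pi s\,m_1$, where $m_1=\min\{1,\alpha(G_1)\}$. Merge them by deleting all their common edges, and give the union the label of $G_2$. The result is again a network. The sum $\sum_G\min\{1,\alpha(G)\}$ decreases by at most $m_1$, so, by Lemma \ref{lemma constants}, $\de$ decreases by at least $\pi s\,m_1/2$. If $m_1<1$, then the area whose label has changed is at most $A\,m_1$. Each step lowers the number of faces, so after finitely many steps we reach an irreducible network. We conclude by setting $m=m_1+m_2+\cdots$.
\end{proof}

\section{Proofs of the main theorems}\label{section proofs}

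We need two results from the next section. Theorem \ref{thm networks} provides $\kappa_1=\kappa_1(N)>0$ such that every nonempty irreducible network satisfies
\begin{equation}\label{key}
\de(\Gamma)\ge2\mu\,(3F-6-E)+\kappa_1\sum_G\big(1-\alpha(G)\big)_+\,.
\end{equation}
Theorem \ref{thm rigidity} concerns connected networks with $N$ faces $G_1,\dots,G_N$ and $3N-6$ edges, such that
\begin{equation}\label{almost}
\Ha^1(\Gamma)\le L_N+\de\,,\qquad|\alpha(G_h)-1|\le\de\quad\mbox{for $h=1,\dots,N$}\,.
\end{equation}
It states that, if $\de$ is small enough in terms of $N$, then $N\in\{6,12\}$ and $|G_h\Delta\E_0(h)|\le C\sqrt\de$ for all $h$ and for some regular partition $\E_0$.

\begin{proof}[Proof of \eqref{main}]
By \eqref{euler}, \eqref{key}, and $\de(\emptyset)=0$, every irreducible network has $\de(\Gamma)\ge0$. Letting $\rho\to0$ in \eqref{red1} we find $\de(\E)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm stability} and of the equality cases in Theorem \ref{thm main}]
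Let $N\ge5$, and let $\E$ have $N$ chambers of area $A$, so that $\de(\E)=P(\E)-L_N$. Assume that $\de(\E)<\de$, with $\de$ small in terms of $N$, and apply Theorem \ref{thm reduction} with $\rho=\de-\de(\E)$. Since $\de(\Gamma)\ge0$, we have $m\le C\de$, and thus
\begin{equation}\label{close}
\de(\Gamma)\le\de\,,\qquad\sum_{h=1}^N|\E(h)\Delta\G(h)|\le C\de\,.
\end{equation}
In particular no chamber of $\G$ is empty, and $F\ge N$. On the other hand \eqref{key} gives
\[
F-N=\sum_G\big(1-\alpha(G)\big)\le C\de\,,\qquad0\le3F-6-E\le C\de\,.
\]
Hence $F=N$, $E=3N-6$, and $\Gamma$ is connected by \eqref{euler}. The faces of $\Gamma$ are the chambers of $\G$, and by \eqref{close} they satisfy \eqref{almost} with $C\de$ in place of $\de$. By Theorem \ref{thm rigidity} we conclude that $N\in\{6,12\}$, and that
\[
\sum_{h=1}^N|\E(h)\Delta\E_0(h)|\le C\sqrt\de
\]
for a suitably labeled regular partition $\E_0$.

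If $N\notin\{6,12\}$, this shows that $P(\E)-L_N$ is bounded below by a positive constant. If $N\in\{6,12\}$, we let $\de\to\de(\E)$ and use the compactness of the rotation group to obtain \eqref{stability} when $\de(\E)$ is small. For the remaining partitions \eqref{stability} holds with a smaller $\kappa$, because the sum in it is at most $8\pi$. Finally $P(\E_0)=L_N$, as $\E_0$ has $3N-6$ edges of length $2\eta_0$.
\end{proof}

\section{The inequality on irreducible networks}\label{section networks}

We begin by recalling the standard properties of the Hopf map $H:\Sp^3\to\Sp^2$. Here $\Sp^3$ is the unit sphere of $\mathbb C^2$, the Hermitian product $\langle\cdot,\cdot\rangle$ is linear in the first variable, and $\dist(z,w)=\arccos\Re\langle z,w\rangle$. The fibers of $H$ are the circles $\{e^{i\zeta}z:\zeta\in\R\}$, and
\begin{equation}\label{chord}
|\langle z,w\rangle|=\cos\frac{\dist_{\Sp^2}(H(z),H(w))}2\,.
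\end{equation}
Every rotation of $\Sp^2$ is induced by a unitary map of $\mathbb C^2$. A piecewise smooth curve $e:[0,1]\to\Sp^2$ has a horizontal lift $\tilde e$, that is, a lift orthogonal to the fibers. It is unique up to a constant phase, and its length is
\[
\lambda(e)=\frac12\,{\rm length}(e)\,.
\]
The complex number
\[
\omega(e)=\langle\tilde e(1),\tilde e(0)\rangle
\]
does not depend on the lift, and is unchanged if $e$ is rotated. The reversed curve $\bar e$ has $\omega(\bar e)=\overline{\omega(e)}$. If $e$ is closed, then $\omega(e)$ is its holonomy. The curvature form of the fibration is half the area form. Hence, by Stokes' theorem, the holonomies of the closed curves that bound a face $G$ have product $e^{i|G|/2}$, for a suitable orientation of $\Sp^2$, which we fix.

For $\zeta\in\R$ we set
\[
d_e(\zeta)=\dist\big(\tilde e(0),e^{i\zeta}\tilde e(1)\big)=\arccos\Re\big(\omega(e)\,e^{i\zeta}\big)\,,\qquad f_e(\zeta)=d_e(\zeta)^2-\zeta^2\,.
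\]
The function $d_e$ is $1$-Lipschitz, and $d_{\bar e}(\zeta)=d_e(-\zeta)$.

\begin{lemma}\label{lemma f}
The function $f_e$ is concave on $\R$, and $f_e\le\lambda(e)^2$.
\end{lemma}

\begin{proof}
If $e$ has constant speed, then the curve $r\mapsto e^{i\zeta r}\tilde e(r)$ has speed $(\lambda(e)^2+\zeta^2)^{1/2}$, because $\tilde e$ is horizontal. This proves the bound. For the concavity we can assume by continuity that $|\omega(e)|<1$. Then $d=d_e$ is smooth with values in $(0,\pi)$, and $(\cos d)''=-\cos d$. Therefore $(d^2/2)''=(d')^2+d\cot d\,\big(1-(d')^2\big)\le1$.
\end{proof}

For $0<t<1$ the map $\phi\mapsto d_e(t\phi)$ is a contraction. We denote its fixed point by $\phi_t(e)\in[0,\pi]$, and we call $\phi(e)=\phi_c(e)$ the {\it angle} of $e$. By definition and by Lemma \ref{lemma f},
\begin{equation}\label{angle}
(1-t^2)\,\phi_t(e)^2=f_e\big(t\,\phi_t(e)\big)\le\lambda(e)^2\,,\qquad\mbox{and so}\qquad\phi(e)\le\frac{\lambda(e)}s\,.
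\end{equation}
The next lemma takes the place of the isoperimetric inequality for polygons.

\begin{lemma}\label{lemma face}
If $G$ is a face of a nonempty network, with area $a$ and sides $e_1,\dots,e_n$, then
\begin{equation}\label{face1}
\sum_{j=1}^n\phi(e_j)\ge\pi\,\chi(a)\,,\qquad\mbox{where}\quad\chi(a)=\min\Big\{\frac aA,\frac{4\pi-a}{4\pi-A}\Big\}\,.
\end{equation}
Moreover, if $a<2\pi$ and $t=1-a/(2\pi)$, then
\begin{equation}\label{face2}
\sum_{j=1}^n\phi_t(e_j)\ge\pi\,.
\end{equation}
\end{lemma}

\begin{proof}
The sides of $G$ form finitely many closed curves. Rotate these curves so that they start at the same point, which does not affect the numbers $\omega(e_j)$. After renumbering, $e_1,\dots,e_n$ are then the consecutive pieces of one closed curve with holonomy $e^{ia/2}$. Let $z_0,\dots,z_n$ be the corresponding subdivision points of a horizontal lift, so that $z_n=e^{ia/2}z_0$. Given $t\in(0,1)$, set
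\begin{equation}\label{wj}
\Phi_j=\sum_{k=1}^j\phi_t(e_k)\,,\qquad w_j=e^{it\Phi_j}z_j\,,\qquad j=0,\dots,n\,.
\end{equation}
Then $\dist(w_{j-1},w_j)=d_{e_j}(t\phi_t(e_j))=\phi_t(e_j)$, and $w_n=e^{i(a/2+t\Phi_n)}w_0$. Since $\dist(w_0,-w_0)=\pi$, the triangle inequality gives
\begin{equation}\label{triangle}
\Phi_n\ge\dist(w_0,w_n)\ge\pi-\Big|\pi-\frac a2-t\,\Phi_n\Big|\,.
\end{equation}
Thus either $(1-t)\Phi_n\ge a/2$, or $(1+t)\Phi_n\ge2\pi-a/2$. The choices $t=c$ and $t=1-a/(2\pi)$ give \eqref{face1} and \eqref{face2}.
\end{proof}

Bending an edge may increase one of its two angles. We now show that their sum is nevertheless controlled by the length, with the same constants as for geodesic edges. This is the heart of the argument.

\begin{lemma}\label{lemma edge}
For every edge $e$ we have
\begin{equation}\label{edge}
\gamma(e):=\lambda(e)+\mu-\sigma\,\frac{\phi(e)+\phi(\bar e)}2\ge0\,.
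\end{equation}
If $\gamma=\gamma(e)$ is small enough in terms of $N$, then
\begin{equation}\label{edge stable}
\phi(e)=\phi_0+O(\sqrt\gamma)\,,\qquad\omega(e)=\cos\eta_0+O(\sqrt\gamma)\,,
\end{equation}
and the length of $e$ exceeds the distance between its endpoints by at most $C\gamma$.
\end{lemma}

\begin{proof}
The statement for $e$ follows from the same estimates as the one for $\bar e$, so we can write $\phi(e)=\phi+v$ and $\phi(\bar e)=\phi-v$ with $v\ge0$. Let $\lambda=\lambda(e)>0$. If $\lambda\ge\sigma\phi$, then $\gamma\ge\mu$. We thus assume that $\lambda<\sigma\phi$. By \eqref{angle} and Lemma \ref{lemma constants} we have $\phi+v\le\lambda/s\le1.175\,\phi$, so that
\begin{equation}\label{v small}
v\le0.175\,\phi\,,\qquad v<c\phi<\phi\le\pi-v\,.
\end{equation}
Set $\omega'=\omega(e)\,e^{icv}$. The equations defining the two angles are $\Re(\omega'e^{\pm ic\phi})=\cos(\phi\pm v)$, that is,
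\begin{equation}\label{re im}
\Re\omega'\,\cos c\phi=\cos\phi\cos v\,,\qquad\Im\omega'\,\sin c\phi=\sin\phi\sin v\,.
\end{equation}
Let $\Theta=d_e(cv)=\arccos\Re\omega'$. By Lemma \ref{lemma f} and $s\le4/5$,
\begin{equation}\label{Theta}
\Theta^2\le\lambda^2+c^2v^2\le(0.94^2+0.175^2)\,\phi^2<\phi^2\,.
\end{equation}

\medskip

\noindent{\it Step one:} We show that $\phi<\pi/2$. From \eqref{re im} we obtain
\[
(\cos^2\phi-\cos^2c\phi)\,(\cos^2v-\cos^2c\phi)=\big(|\omega'|^2-1\big)\cos^2c\phi\,\sin^2c\phi\le0\,.
\]
By \eqref{v small} we have $|\cos c\phi|<\cos v$, and hence $|\cos\phi|\le|\cos c\phi|$. As $c\phi<\phi\le\pi$, this forces $c\phi<\pi/2$, so that $0<\cos c\phi<\cos v$. If we had $\phi\ge\pi/2$, then \eqref{re im} would give $\cos\Theta\le\cos\phi$, against \eqref{Theta}.

\medskip

\noindent{\it Step two:} We can now write $\eta=\eta(\phi)\in(0,\pi/2)$, and \eqref{re im} becomes $\cos\Theta=\cos\eta\cos v$. We claim that
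\begin{equation}\label{pythagoras}
\Theta^2\ge\eta^2+x^2\,,\qquad\mbox{where}\quad x^2=v^2\Big(1-\frac{4\eta^2}{\pi^2}\Big)\,.
\end{equation}
Indeed, let $p_j=(2j+1)\pi/2$ for $j\ge0$. Then $x^2/(p_j^2-\eta^2)\le v^2/p_j^2<1$, and the product formula for the cosine gives
\[
\frac{\cos\sqrt{\eta^2+x^2}}{\cos\eta}=\prod_{j\ge0}\Big(1-\frac{x^2}{p_j^2-\eta^2}\Big)\ge\prod_{j\ge0}\Big(1-\frac{v^2}{p_j^2}\Big)=\cos v\,.
\]
Since $\eta^2+x^2<\pi^2/4$, this proves \eqref{pythagoras}.

\medskip

\noindent{\it Step three:} Let $b=4v^2/\pi^2$. By \eqref{v small} and step one, $b\le0.031$. From \eqref{Theta} and \eqref{pythagoras},
\[
\lambda^2\ge\eta^2+x^2-c^2v^2=(1-b)\,\eta^2+b\,\Big(\frac{\pi s}2\Big)^2\,.
\]
As $\pi s/2\ge\eta(1)$, the concavity of the square root yields
\begin{equation}\label{lambda}
\lambda\ge(1-b)\,\eta(\phi)+b\,\eta(1)\,.
\end{equation}
Set $g(\phi)=\eta(\phi)+\mu-\sigma\phi$. By Lemma \ref{lemma constants} we have $g(\phi)\ge(\phi-\phi_0)^2/C$ on $[0,1]$, and $g(1)>0$. If $\phi\ge1$, then, since $\eta$ is convex and $(1-b)\,\eta'(1)\ge0.969\cdot1.04\,\sigma>\sigma$, we deduce from \eqref{lambda} that $\lambda\ge\eta(1)+\sigma(\phi-1)$. This means that $\gamma\ge g(1)$. If $\phi<1$, then \eqref{lambda} gives
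\begin{equation}\label{gamma}
\gamma\ge g(\phi)+b\,\big(\eta(1)-\eta(\phi)\big)\ge0\,.
\end{equation}
This completes the proof of \eqref{edge}.

If $\gamma<\min\{\mu,g(1)\}$, then we are in the last case. For small $\gamma$, \eqref{gamma} implies first that $|\phi-\phi_0|\le C\sqrt\gamma$, and then that $v\le C\sqrt\gamma$. By \eqref{re im},
\[
\Re\omega'=\cos\eta(\phi)+O(\gamma)\,,\qquad\Im\omega'=O(\sqrt\gamma)\,,
\]
and \eqref{edge stable} follows for both $e$ and $\bar e$. Moreover $|\omega(e)|=\cos\eta(\phi)+O(\gamma)$, so by \eqref{chord} the endpoints of $e$ lie at distance $2\eta(\phi)+O(\gamma)$. We conclude since $\lambda=\eta(\phi)+\gamma-g(\phi)\le\eta(\phi)+\gamma$.
\end{proof}

For a network with $N$ faces of area $A$, the bound $\Ha^1(\Gamma)\ge L_N$ already follows by adding up \eqref{face1} and \eqref{edge}, and by using \eqref{LN} and \eqref{euler}. If a chamber is disconnected, however, then Euler's formula allows for more edges, and we need to improve \eqref{face1} on faces of area less than $A$. To this end we distribute the excess $\gamma(e)$ between the two orientations of each edge.

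\begin{lemma}\label{lemma weights}
One can assign a weight $y(e)$ to each oriented edge, in such a way that
\begin{gather}\label{y1}
y(e)+y(\bar e)=\frac2\sigma\,\big(\lambda(e)+\mu\big)\,,
\\\label{y2}
y(e)\ge\phi(e)\,,\qquad y(e)\ge0.7\,\frac{\lambda(e)}s+\frac\mu\sigma\,,
\\\label{y3}
y(e)\ge\frac{1+4\alpha}5\,\phi_t(e)\qquad\mbox{if $0.3\le\alpha\le1$ and $t=1-(1-c)\alpha$}\,.
\end{gather}
\end{lemma}

\begin{proof}
Orient the edge so that $\phi(e)\ge\phi(\bar e)$. Let $B$ be the right-hand side of \eqref{y1}, and let $\ell=\lambda(e)/s$. By \eqref{edge}, \eqref{angle}, and Lemma \ref{lemma constants},
\[
B\ge\phi(e)+\phi(\bar e)\,,\qquad\ell\ge\phi(e)\,,\qquad B\ge1.7\,\ell+\frac{2\mu}\sigma\,.
\]
We define
\[
y(\bar e)=\min\big\{B/2,\max\{B-\ell,\phi(\bar e)\}\big\}\,,\qquad y(e)=B-y(\bar e)\,.
\]
Then $y(\bar e)\ge\phi(\bar e)$ and $y(e)\ge\min\{\ell,B-\phi(\bar e)\}\ge\phi(e)$, while $y(e)\ge y(\bar e)\ge\min\{B/2,B-\ell\}$. This proves \eqref{y2} for both orientations. Moreover, if $y(e)<\ell$, then $\phi(\bar e)>B-\ell\ge0.7\,\phi(e)$. Hence, for {\it every} oriented edge $e$,
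\begin{equation}\label{alternative}
\mbox{either}\qquad y(e)\ge\frac{\lambda(e)}s\,,\qquad\mbox{or}\qquad\phi(\bar e)\ge0.7\,\phi(e)\,.
\end{equation}

To prove \eqref{y3}, let $e$ have either orientation, and set
\[
\tau=\frac{1+4\alpha}5\,,\qquad\psi=\phi_t(e)\,,\qquad r^2=\frac{1-t^2}{s^2}=\alpha\,\frac{1+t}{1+c}\ge\alpha\,.
\]
In the first case of \eqref{alternative}, \eqref{angle} gives $y(e)\ge\sqrt\alpha\,\psi\ge\tau\psi$, because $\sqrt\alpha\ge\tau$ for $1/16\le\alpha\le1$.

In the second case we write $\phi=\phi(e)$ and $\bar\phi=\phi(\bar e)$, and show that $\phi\ge\tau\psi$. Suppose that $\phi<\tau\psi$. Then $\phi>0$, since $\phi=0$ would mean $\omega(e)=1$ and $\psi=0$. Thus $-c\bar\phi<c\phi<t\psi$. By \eqref{angle}, the concave function $f_e/s^2$ takes the values $\bar\phi^2$, $\phi^2$, and $r^2\psi^2$ at these three points. It follows that
\[
r^2\psi^2\le\phi^2+(\phi-\bar\phi)\Big(\frac{t\psi}c-\phi\Big)\le0.7\,\phi^2+0.3\,\frac tc\,\phi\,\psi\,,
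\]
and therefore
\begin{equation}\label{absurd}
r^2<0.7\,\tau^2+0.3\,\frac tc\,\tau\,.
\end{equation}
Let $\beta=1-\alpha\le0.7$, and let $\theta=(t-c)/2=(1-c)\beta/2\le0.14$. Then $r^2\ge\alpha(1+\theta)$, while $0.3\,t/c\le0.3+\theta$ as $c\ge0.6$. Since $\tau-\alpha=\beta/5$, $1-\tau=4\beta/5$, and $\tau\ge0.44$, we find
\[
r^2-0.7\,\tau^2-0.3\,\frac tc\,\tau\ge0.7\,\tau(1-\tau)-(\tau-\alpha)(1+\theta)=\frac\beta5\,(2.8\,\tau-1-\theta)\ge0\,,
\]
which contradicts \eqref{absurd}.
\end{proof}

We can now prove the two results used in section \ref{section proofs}.

\begin{theorem}\label{thm networks}
There exists $\kappa_1>0$, depending on $N$ only, such that \eqref{key} holds for every nonempty irreducible network $\Gamma$.
\end{theorem}

\begin{proof}
Let $G$ be a face with area $a$ and sides $e_1,\dots,e_n$. Set $\alpha=\alpha(G)$ and
\[
Y(G)=\frac1\pi\sum_{j=1}^ny(e_j)\,,\qquad T(a)=\e\,\Big(1-\frac a{2\pi}\Big)+(1-\e c)\,\chi(a)\,.
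\]
Notice that $T(a)=\alpha+\e(1-\alpha)$ if $\alpha\le1$. We claim that
\begin{equation}\label{claim}
Y(G)\ge T(a)+\kappa_0\,(1-\alpha)_+\,,\qquad\kappa_0=\min\{\e/6,\,0.009\}\,.
\end{equation}

\medskip

\noindent{\it Case one:} $\alpha\ge1$. On $[A,4\pi]$ the function $T-\chi$ is affine, with values $0$ at $A$ and $-\e$ at $4\pi$. Thus $Y(G)\ge\chi(a)\ge T(a)$ by \eqref{y2} and \eqref{face1}.

\medskip

\noindent{\it Case two:} $0.3\le\alpha<1$. Since $1-(1-c)\alpha=1-a/(2\pi)$, we can combine \eqref{y3} with \eqref{face2}. As $\e\le0.18$, we get
\[
Y(G)\ge\alpha+0.2\,(1-\alpha)\ge T(a)+0.02\,(1-\alpha)\,.
\]

\medskip

\noindent{\it Case three:} $\alpha<0.3$. Let $z=\sqrt\alpha<0.55$. By \eqref{isop} and irreducibility,
\[
\pi s\,z\le\sum_{j=1}^n\lambda(e_j)<n\,\pi s\,z^2\,,
\]
so that $z>1/n$ and $n\ge2$. By \eqref{y2} we have $Y(G)\ge0.7\,z+n\e/6$, that is,
\begin{equation}\label{small}
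Y(G)-T(a)\ge0.7\,z-z^2+\e\,\Big(\frac n6-1+z^2\Big)\,.
\end{equation}
If $n\ge7$, the right-hand side is at least $\e/6$. Let $2\le n\le6$. The right-hand side of \eqref{small} is affine in $\e\in[0,0.2]$ and concave in $z\in[1/n,0.55]$, so it suffices to evaluate it at the extreme values. For $\e=0$ it is at least $0.08$. For $\e=0.2$ it equals $0.7\,z-0.8\,z^2-(6-n)/30$. At $z=0.55$ this is at least $0.143-2/15>0.009$. At $z=1/n$, for $n=2,\dots,6$, it exceeds $0.016$, $0.044$, $0.058$, $0.074$, and $0.094$ respectively. This proves \eqref{claim}.

\medskip

Since the areas of the faces add up to $4\pi$, and $\chi(a)=\frac N{N-1}\big(\min\{1,\alpha\}-\frac a{4\pi}\big)$, we obtain from \eqref{LN} and $\pi\sigma\e=6\mu$ that
\[
\pi\sigma\sum_GT(|G|)=2\mu\,(3F-6)+\frac{L_N}{N-1}\Big(\sum_G\min\{1,\alpha(G)\}-1\Big)\,.
\]
On the other hand, \eqref{y1} gives $\Ha^1(\Gamma)=\pi\sigma\sum_GY(G)-2\mu E$. Adding up \eqref{claim} over the faces, we find \eqref{key} with $\kappa_1=\pi\sigma\kappa_0$.
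\end{proof}

\begin{theorem}\label{thm rigidity}
There exists $\de_0>0$, depending on $N$ only, with the following property. Let $\Gamma$ be a connected network with $N$ faces $G_1,\dots,G_N$ and $3N-6$ edges, which satisfies \eqref{almost} for some $\de\in(0,\de_0)$. Then $N\in\{6,12\}$, and there is a regular partition $\E_0$ such that $|G_h\Delta\E_0(h)|\le C\sqrt\de$ for every $h$.
\end{theorem}

\begin{proof}
{\it Step one:} Let $\Phi(G_h)$ be the sum of the angles of the sides of $G_h$. By the definition of $\gamma(e)$ and by \eqref{LN}, summing over unoriented edges,
\[
2\sum_e\gamma(e)+\sigma\sum_{h=1}^N\big(\Phi(G_h)-\pi\big)=\Ha^1(\Gamma)-L_N\le\de\,.
\]
We know that $\gamma(e)\ge0$, and that $\Phi(G_h)\ge\pi-C\de$ by \eqref{face1}. Therefore
\begin{equation}\label{all small}
\gamma(e)\le C\de\,,\qquad|\Phi(G_h)-\pi|\le C\de\,,
\end{equation}
for all $e$ and $h$. By \eqref{edge stable}, the number of sides of each face is $\pi/\phi_0+O(\sqrt\de)$, where $\pi/\phi_0=6-12/N$. If $\de_0$ is small, then $6-12/N$ must be an integer. So either $N=6$ and all faces have $n=4$ sides, or $N=12$ and all faces have $n=5$ sides.

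\medskip

\noindent{\it Step two:} We show that each face $G_h$ is close to a regular polygon. As $\Gamma$ is connected, its sides $e_1,\dots,e_n$ form a single closed curve, with vertices $x_0,\dots,x_n=x_0$. By \eqref{chord} and \eqref{edge stable}, consecutive vertices lie at distance $2\eta_0+O(\sqrt\de)$.

Let $w_0,\dots,w_n$ be as in \eqref{wj}, with $t=c$. Since $\pi-A/2=c\pi$, we deduce from \eqref{triangle} and \eqref{all small} that $\dist(w_0,w_n)\ge\Phi(G_h)-C\de$. By the triangle inequality,
\[
\dist(w_0,w_2)\ge\dist(w_0,w_1)+\dist(w_1,w_2)-C\de\,.
\]
The two distances on the right-hand side equal $\phi_0+O(\sqrt\de)$. By the spherical law of cosines, the triangle $w_0w_1w_2$ has angle $\pi-O(\sqrt\de)$ at $w_1$, so that $w_2=2\cos\phi_0\,w_1-w_0+O(\sqrt\de)$. Moreover, by \eqref{edge stable},
\[
\langle w_1,w_0\rangle=\omega(e_1)\,e^{ic\phi(e_1)}=\frac2{\sqrt3}\,\cos\phi_0\,e^{i\pi/6}+O(\sqrt\de)\,.
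\]
It follows that
\[
\langle w_2,w_0\rangle=\cos2\phi_0+\frac{2i}{\sqrt3}\,\cos^2\phi_0+O(\sqrt\de)\,.
\]
By \eqref{chord}, $x_0\cdot x_2=2|\langle w_2,w_0\rangle|^2-1$. Up to $O(\sqrt\de)$, this equals $-1/3$ if $N=6$, and $1/3$ if $N=12$. These are the values for a diagonal of a face of the cube and of the dodecahedron.

Any side can be taken as $e_1$, and, as $n\le5$, any two vertices are joined by at most two sides. So the Gram matrix of $x_1,\dots,x_n\in\R^3$ differs by $O(\sqrt\de)$ from that of the vertices of a chamber of a regular partition. Three consecutive vertices of such a chamber are linearly independent. Hence there is a congruent copy $R_h$ of this chamber whose vertices lie within $C\sqrt\de$ of $x_1,\dots,x_n$, in the same order.

By Lemma \ref{lemma edge} and \eqref{all small}, the length of each $e_j$ exceeds that of its chord by $O(\de)$, so $e_j$ stays within $C\sqrt\de$ of the chord. Thus $\partial G_h$ lies in the $C\sqrt\de$-neighborhood of $\partial R_h$. Each of the two components of the complement of this neighborhood is either contained in $G_h$ or disjoint from it. Since $|G_h|=A+O(\de)$ and $0<A<2\pi$, we conclude that $|G_h\Delta R_h|\le C\sqrt\de$.

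\medskip

\noindent{\it Step three:} Suppose that $G_h$ and $G_k$ share an edge. Then a side of $R_h$ and a side of $R_k$ have the same endpoints, up to $O(\sqrt\de)$. Hence $R_k$ lies within Hausdorff distance $C\sqrt\de$ of either $R_h$ or the mirror image of $R_h$ across that side. The first possibility is excluded, because $G_h\cap G_k=\emptyset$. The regular partition $\E_0$ having $R_1$ as a chamber is invariant under the reflections across its edges. Since any two faces of $\Gamma$ are joined by a chain of at most $N$ adjacent faces, every $R_h$ lies within $C\sqrt\de$ of a chamber of $\E_0$. These $N$ chambers are distinct, again because the faces are disjoint. We label them accordingly, and the proof is complete.
\end{proof}

\appendix

\section{Estimates on the constants}\label{appendix}

\begin{proof}[Proof of Lemma \ref{lemma constants}]
For $0<\phi<\pi/2$ let $k=\tan c\phi/\tan\phi$. Since
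\[
\phi\,\frac{k'}k=\frac{2c\phi}{\sin2c\phi}-\frac{2\phi}{\sin2\phi}<0\,,
\]
$k$ decreases from $c$ to $0$. The definition of $\eta$ gives $\sin\eta=\sqrt{1-k^2}\,\sin\phi$ and $\eta'\tan\eta=(1-ck)\tan\phi$. Hence
\begin{equation}\label{eta prime}
\eta'(\phi)=\frac{W(\phi)}{\cos c\phi}\,,\qquad W=\frac{1-ck}{\sqrt{1-k^2}}\,.
\end{equation}
A direct computation shows that
\[
\frac{W^2}{s^2}=\frac14\Big(U+2+\frac1U\Big)\,,\qquad
U=\frac{(1-k)(1+c)}{(1+k)(1-c)}=\frac{\sin(\phi-c\phi)}{\phi-c\phi}\cdot\frac{\phi+c\phi}{\sin(\phi+c\phi)}\,.
\]
As $k$ decreases from $c$, $U$ increases from $1$. So $W$ is increasing and $W\ge s$. By \eqref{eta prime}, $\eta'>0$ and $\eta''>0$. Since $\eta(0)=0$, this implies $\mu>0$.

From $c\ge3/5$ we get $\phi_0\le5\pi/18<1$ and $\phi_0+c\phi_0\le4\pi/9$. Therefore $U(\phi_0)\le(4\pi/9)/\sin(4\pi/9)<1.42$, and
\[
\frac{\sigma^2}{s^2}=\frac43\,\frac{W(\phi_0)^2}{s^2}\le\frac13\Big(1.42+2+\frac1{1.42}\Big)<1.375<1.175^2\,.
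\]
By \eqref{LN}, this gives $L_N/(N-1)\le\frac54\,\pi\sigma\le\frac32\,\pi s$. Next,
\[
\eta_0\ge s\int_0^{\phi_0}\frac{d\phi}{\cos c\phi}=\frac{3\log3}\pi\,s\,\phi_0\,,
\]
so that
\[
\e=\frac1c\Big(1-\frac{\eta_0}{\sigma\phi_0}\Big)\le\frac53\Big(1-\frac{3\log3}{1.175\,\pi}\Big)<\frac53\,(1-0.892)=0.18\,.
\]
Since $\tan x\le x\tan1$ on $[0,1]$ and $\tan1<2$, we have
\[
\eta(1)^2\le-2\log\cos\eta(1)=2\int_c^1\tan x\,dx\le s^2\tan1\le\Big(\frac{\pi s}2\Big)^2\,.
\]
Finally, by \eqref{eta prime} and the monotonicity of $W$,
\[
\frac{\eta'(1)}\sigma\ge\frac{\cos(\pi/6)}{\cos(3/5)}>\frac{0.866}{0.826}>1.04\,.\qedhere
\]
\end{proof}

\end{document}
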